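\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mB}{\mathfrak{B}}
\newcommand{\mL}{\mathfrak{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Kt}{\widetilde{K}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\bm}{\mathbf{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Barc}{Bar}
\DeclareMathOperator{\Cob}{Cob}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cok}{cok}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
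\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{intro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\title{Quantization of braided Lie bialgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We define Lie bialgebras in a semisimple braided category with finite braid group images, and prove that they classify its connected graded Hopf algebras. The operations are indexed by the relations of a Nichols algebra, and the axioms are three quadratic identities. This extends the graded Etingof--Kazhdan correspondence from vector spaces to, for instance, Yetter--Drinfeld modules over any finite group.
\end{abstract}

Our goal is to classify connected graded braided Hopf algebras by data of Lie type. For complex vector spaces, two classical theorems do this. Cartier and Milnor--Moore recover a cocommutative Hopf algebra from a Lie algebra, and Etingof--Kazhdan \cite{EK} remove cocommutativity by passing to Lie bialgebras. In both cases the Hopf algebra is a flat deformation of a symmetric algebra. It is determined by its first order term, and this term need only satisfy quadratic identities.

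In a braided category it has not been clear what should replace those identities. Kharchenko \cite{Kh}, Ardizzoni \cite{Ar} and Westerland \cite{W} proved structure theorems for primitively generated braided Hopf algebras. In \cite{W} the role of a Lie algebra is played by an algebra over a large braided operad, together with a diagonal defined through its enveloping algebra. No presentation of that operad is known, and Westerland asks for generators and relations for the operations on primitives, and for a smaller structure which still determines the Hopf algebra.

The symmetric case suggests where to look. A Lie bracket is defined on $\wedge^2 L$, the space of relations of $\Sym(L)$, and the Jacobi identity lives on $\wedge^3L$, the relations among the relations. The braided counterpart of $\Sym(L)$ is the Nichols algebra $\mB(L)$. So for a positively graded object $L$ of a semisimple braided category $\bC$ we put
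$$\Lambda_pL := \Tor_p^{\mB(L)}(\one,\one), \qquad \Lambda^pL := \Cotor^p_{\mB(L)}(\one,\one).$$
Both equal $L$ when $p=1$. A \emph{bracket} and a \emph{cobracket} are graded maps
$$b:\Lambda_2L\to L, \qquad \delta: L\to\Lambda^2L .$$

Assume that $\bC$ has \emph{property} {\bf F}: braid groups act on tensor powers through finite quotients. This is the finiteness condition used in \cite{W}. We will see that $(b,\delta)$ then extends linearly to maps $\partial:\Lambda_pL\to\Lambda_{p-1}L$ and $\partial:\Lambda^pL\to\Lambda^{p+1}L$. It also determines, one degree at a time, a map $\pi:\Lambda_2L\to\Lambda^2L$ which is quadratic in $(b,\delta)$. We call $L$ a \emph{braided Lie bialgebra} if
\begin{equation}\label{axioms}
b\circ\partial=0,\qquad \partial\circ\delta=0,\qquad \delta\circ b=\pi .
\end{equation}
For vector spaces these are the Jacobi, co-Jacobi and cocycle identities. Our main result is:

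\begin{intro}\label{main}
If $\bC$ has property {\bf F}, there is an equivalence $L\mapsto U(L)$ from the groupoid of braided Lie bialgebras in $\bC$ to the groupoid of connected graded Hopf algebras in $\bC$.
\end{intro}

The Hopf algebras here need not be primitively generated. The equivalence comes with a Poincar\'e--Birkhoff--Witt theorem:

\begin{intro}\label{pbw}
As a graded object, $U(L)$ is $\mB(L)$. In each degree its product and coproduct are polynomial in $(b,\delta)$, with constant terms those of $\mB(L)$. There is a Hopf filtration of $U(L)$, finite in each degree, whose associated graded Hopf algebra is $\mB(L)$.
\end{intro}

It also comes with a Chevalley--Eilenberg theorem, in which no terms of higher order in $(b,\delta)$ appear:

\begin{intro}\label{ce}
For a braided Lie bialgebra $L$ we have $\partial^2=0$, and
$$\Tor^{U(L)}_*(\one,\one)\cong H_*(\Lambda_\bullet L,\partial),\qquad \Cotor_{U(L)}^*(\one,\one)\cong H^*(\Lambda^\bullet L,\partial).$$
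In particular, the indecomposables of $U(L)$ are $\cok b$ and its primitives are $\ker\delta$.
\end{intro}

These theorems apply to Yetter--Drinfeld modules over every finite group, and to diagonal braidings at all roots of unity. They classify the pre-Nichols and post-Nichols algebras of the lifting method \cite{AS} by quadratic equations, with no restriction on dimension or growth. They also present the primitives of a tensor algebra as the kernel of the cobracket on an object generated by brackets, subject only to the Jacobi identity (Corollary \ref{free}).

The proof has an algebraic part and an arithmetic part. In section \ref{build} we parametrize Hopf algebras by pairs $(b,\delta)$ satisfying polynomial equations of uncontrolled degree. In sections \ref{weights} and \ref{proof} we show that a change of coordinates makes these equations quadratic. For this we use the perverse sheaves that Kapranov and Schechtman \cite{KS1,KS2} attach to a braided Hopf algebra. A Frobenius element acts on the whole parameter space, and purity forces its weights to be $1$ on the coordinates and $2$ on the equations, up to sign.

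Two limitations should be noted. We treat only graded Hopf algebras, and we construct $U$ only on isomorphisms. As in \cite{EK}, the construction of $U$ involves choices, although the axioms (\ref{axioms}) do not. Section \ref{compare} discusses earlier work.

\section{Background and technical lemmas}

\subsection{Braided categories}

Throughout, $\bC$ is a $\C$-linear, semisimple, braided monoidal category with objects of finite length and finite dimensional morphism spaces. From section \ref{lie} on, we assume that it has property {\bf F}. Examples are the finite dimensional Yetter--Drinfeld modules over a finite group \cite[\S1.3]{W}, all weakly group-theoretical braided fusion categories \cite{GN}, and vector spaces graded by an abelian group with a bicharacter of finite order.

For a commutative $\C$-algebra $R$, let $\bC_R$ be the category of finite sums $\bigoplus M_X\otimes X$. Here $X$ runs over the simple objects of $\bC$, and the $M_X$ are finitely generated $R$-modules. Tensor products are taken over $R$. An object is \emph{projective} if each $M_X$ is. Statements about modules and sheaves of modules are applied to $\bC_R$ one $X$ at a time.

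\subsection{Hopf algebras and their bar complexes}

A \emph{Hopf algebra over $R$} will always mean a graded bialgebra $A=\bigoplus_{n\ge0}A_n$ with $A_0=R\otimes\one$ and each $A_n\in\bC_R$ projective. The antipode is automatic. An \emph{$n$-truncated} Hopf algebra consists of $A_0,\dots,A_n$ with the structure maps and axioms of total degree at most $n$.

For $n\geq 1$, let $C_p$ be the sum of the objects $A_{n_1}\otimes\dots\otimes A_{n_p}$ over all compositions of $n$ into $p$ positive parts. The bar complex $\Barc_n(A)$ has $C_p$ in cohomological degree $1-p$, and the cobar complex $\Cob_n(A)$ has $C_p$ in degree $p-1$. They compute the degree $n$ parts of $\Tor_p$ and $\Cotor^p$. Their zeroth cohomology objects are the indecomposables $Q(A)_n$ and the primitives $P(A)_n$.

A \emph{graded object} is a sequence $L=(L_n)_{n\ge1}$ in $\bC$. Its Nichols algebra $\mB(L)$, graded by total degree, is characterized by isomorphisms $L\cong P(\mB(L))\cong Q(\mB(L))$, the second being the natural map. Its part of degree less than $n$ depends only on $L_{<n}$.

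\subsection{Equivariant modules}

A complex of projectives is \emph{minimal} at a maximal ideal $\mm$ if its differential vanishes modulo $\mm$. An \emph{elementary} complex is one of the form $P\xrightarrow{\rm id}P$, placed in two adjacent degrees.

\begin{lem}\label{nak}
Let a reductive group $H$ act on a finitely generated $\C$-algebra $\OO$, preserving a maximal ideal $\mm$, with $\OO^H=\C$. Let $M$ be a finitely generated equivariant module.
\begin{enumerate}
\item If $M=\mm M$, then $M=0$.
\item If $M$ is projective, then $M\cong\OO\otimes M/\mm M$ equivariantly. A bounded equivariant complex of such modules is equivariantly the sum of a minimal complex and elementary complexes.
\item Each isotypic component of $M$ maps isomorphically to that of $M/\mm^rM$ for $r\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
Invariants separate disjoint closed invariant subsets of $\Spec\OO$. Hence the support of a nonzero $M$ contains $\mm$, which gives 1.

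For 2, lift $M/\mm M$ equivariantly to $M$, and apply 1 to the cokernel and then the kernel of $\OO\otimes M/\mm M\to M$. If a differential is nonzero modulo $\mm$, some component of it between equivariant summands is an isomorphism modulo $\mm$. It is an isomorphism by 1, so an elementary complex splits off. Repeat.

For 3, isotypic components are finitely generated over $\OO^H=\C$, and $\bigcap_r\mm^rM=0$ by Krull's theorem and 1.
\end{proof}

\section{Building a Hopf algebra one degree at a time}\label{build}

\subsection{Factorizations}

\begin{defn}
A \emph{factorization} of a complex $K$ is an object $M$ with maps $b:K^{-1}\to M$ and $\delta:M\to K^0$ such that
\begin{equation}\label{fact}
b\,d^{-2}=0,\qquad d^0\delta=0,\qquad \delta\, b=d^{-1}.
\end{equation}
\end{defn}

A factorization defines two complexes with $M$ in degree $0$:
$$K^-=[\cdots\to K^{-2}\to K^{-1}\xrightarrow{b}M],\qquad K^+=[M\xrightarrow{\delta}K^0\to K^1\to\cdots].$$
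They fit into a distinguished triangle
\begin{equation}\label{tri}
K^+\to K^-\to K\to K^+[1].
\end{equation}
The first map is the identity of $M$. Up to signs, the last is $b$ in degree $-1$ and the identity in higher degrees.

Let $A$ be an $(n-1)$-truncated Hopf algebra. The objects $C_p$ are then defined for $p\ge2$. So is a map $u:C_2\to C_2$, which sends $x\otimes y$ to the part of $\Delta(x)\Delta(y)$ having positive degree in both factors. This uses only products of degree less than $n$. Splice the bar and cobar differentials along $u$, with $u$ going from degree $-1$ to degree $0$:
$$\Kt_n(A):=[\cdots\to C_3\to C_2\xrightarrow{u}C_2\to C_3\to\cdots].$$
This is a complex. Indeed, $u(xy\otimes z)$ and $u(x\otimes yz)$ are both computed by $\Delta(x)\Delta(y)\Delta(z)$, and the argument on the other side is dual.

\begin{lem}\label{extend}
Extensions of $A$ to an $n$-truncated Hopf algebra are the same as factorizations of $\Kt_n(A)$ with $M$ projective. For these, $K^-=\Barc_n$ and $K^+=\Cob_n$.
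\end{lem}

\begin{proof}
Take $M=A_n$, with $b$ the product and $\delta$ the reduced coproduct. The equations (\ref{fact}) are associativity, coassociativity and the bialgebra axiom in degree $n$.
\end{proof}

\begin{lem}\label{reduce}
If $\Kt$ is the sum of $K$ and elementary complexes, then the groupoids of factorizations of $\Kt$ and of $K$ are equivalent. Corresponding triangles (\ref{tri}) differ by elementary summands.
\end{lem}

\begin{proof}
The first two equations of (\ref{fact}) force $b$ and $\delta$ to vanish on the elementary summands in degrees $(-2,-1)$ and $(0,1)$. For a summand $P\to P$ in degrees $(-1,0)$, the composite $P\to M\to P$ is the identity. So $M=P\oplus M'$ canonically, with $M'$ the kernel of $M\to P$. The off-diagonal entries of $\delta b=d^{-1}$ say that $K^{-1}$ maps into $M'$, and that $P$ maps to zero in $K^0$. Thus $M'$ is a factorization of the remaining complex, and it determines $M$.
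\end{proof}

\begin{lem}\label{nichols}
For $A=\mB(L)$, the cohomology of $\Kt_n(A)$ is
$$\Kb_n^a=(\Lambda_{1-a}L)_n\quad(a<0),\qquad \Kb^a_n=(\Lambda^{a+2}L)_n\quad(a\ge0).$$
Regard $\Kb_n$ as a complex with zero differential. Then $A_n$ corresponds to its factorization with $M=L_n$ and $b=\delta=0$.
\end{lem}

\begin{proof}
Over $\C$, the complex $\Kt_n$ is the sum of its cohomology and elementary complexes. In the factorization given by Lemma \ref{reduce} we have $\delta b=0$, $\ker\delta=P(A)_n$ and $\cok b=Q(A)_n$. Since $\ker\delta\to\cok b$ is an isomorphism, $b=\delta=0$ and $M=L_n$. So $K^-$ and $K^+$ have zero differential, which identifies the terms of $\Kb_n$.
\end{proof}

\subsection{The universal family}

Fix a graded object $L$. The group $H_n=\prod_{m\le n}\Aut(L_m)$ is a product of general linear groups. Put
$$T_n=\Hom\big((\Lambda_2L)_n,L_n\big)\times\Hom\big(L_n,(\Lambda^2L)_n\big).$$
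We construct finitely generated $H_n$-algebras $\OO_n$ with $\OO_n^{H_n}=\C$ and an invariant maximal ideal $\mm$. Each carries an equivariant $n$-truncated Hopf algebra $\cA$, whose reduction modulo $\mm$ is the truncation of $\mB(L)$.

Begin with $\OO_0=\C$. Given $\OO_{n-1}$, use Lemma \ref{nak} to split $\Kt_n(\cA)$ equivariantly into elementary complexes and a minimal complex $K_n$. Choose equivariant identifications $K^a_n\cong\OO_{n-1}\otimes\Kb_n^a$ lifting the identity. We make these choices once for each isomorphism class of $L_{<n}$. Let $(b_n,\delta_n)$ be the coordinates on $T_n$, and define
\begin{equation}\label{On}
\OO_n:=\OO_{n-1}[b_n,\delta_n]\big/\big(b_nd^{-2},\ d^0\delta_n,\ \delta_nb_n-d^{-1}\big).
\end{equation}
The new coordinates are adjoined to $\mm$. By construction, $\OO_n\otimes L_n$ is a factorization of $\OO_n\otimes_{\OO_{n-1}}K_n$. Lemmas \ref{extend} and \ref{reduce} extend $\cA$ to degree $n$, and Lemma \ref{nichols} identifies its reduction.

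It remains to compute the invariants. By the first fundamental theorem of invariant theory, the $\Aut(L_n)$-invariants of $\OO_{n-1}[b_n,\delta_n]$ are generated over $\OO_{n-1}$ by the entries of $\delta_nb_n$. In $\OO_n$ these equal the entries of $d^{-1}$. Hence $\OO_n^{H_n}$ is a quotient of $\OO_{n-1}^{H_{n-1}}=\C$.

Write $S_n=\Spec\OO_n$, $S=\varprojlim S_n$ and $H=\prod_m\Aut(L_m)$. We call the point $\mm$ the \emph{origin}.

\begin{prop}\label{moduli}
Taking fibres of $\cA$ is an equivalence from the disjoint union of the action groupoids $S(\C)/H$, over all isomorphism classes of $L$, to the groupoid of Hopf algebras over $\C$.

Further, every deformation of $\mB(L)$, or of a truncation of it, over a finite dimensional local algebra $R$ is pulled back from an $R$-point centred at the origin.
\end{prop}

\begin{proof}
Induct on the degree. Suppose that $A_{<n}$ has been identified with the fibre at $s\in S_{n-1}$. Then $A_n$ is a factorization $M$ of the fibre of $K_n$ at $s$. Taking $L_n=M$, this is a point of $S_n$ over $s$. The same argument applies to deformations, where $M\cong R\otimes L_n$.

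Every fibre of $\cA$ is isomorphic to $\mB(L)$ as a graded object. This determines $L$ up to isomorphism, one degree at a time. Finally, consider an isomorphism between two fibres. By induction it is given in degrees less than $n$ by a unique element of $H_{n-1}$. Its extension to degree $n$ is an isomorphism of factorizations, that is, a unique element of $\Aut(L_n)$ carrying one pair $(b_n,\delta_n)$ to the other.
\end{proof}

\section{Braided Lie bialgebras}\label{lie}

Nothing so far controls the degrees of the polynomials $d^a$ in (\ref{On}). The following theorem is the heart of the paper; we prove it in section \ref{proof}.

\begin{thm}\label{homog}
Suppose that $\bC$ has property {\bf F}. There are compatible $H_n$-stable gradings on the algebras $\OO_n$, with $\mm$ the part of positive degree, and equivariant identifications $K_n^a\cong\OO_{n-1}\otimes\Kb_n^a$ lifting the identity, with the following property. The matrix entries of $b_n$, of $\delta_n$, and of $d^a$ for $a\ne-1$ are homogeneous of degree $1$. Those of $d^{-1}$ are homogeneous of degree $2$.
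\end{thm}

Changing the identifications multiplies $b_n$ and $\delta_n$ by invertible matrices over $\OO_{n-1}$, so the presentation (\ref{On}) remains valid. In these new coordinates, $S$ is a cone in $T=\prod T_n$ defined by quadrics. We now describe the cone without reference to any choices.

A deformation of $\mB(L)$ over $\C[t]/t^2$ has Bockstein maps $\Lambda_pL\to\Lambda_{p-1}L$ and $\Lambda^pL\to\Lambda^{p+1}L$, coming from its bar and cobar complexes. Call the two maps $\Lambda_2L\to L$ and $L\to\Lambda^2L$ its \emph{first order term}.

\begin{defn}
A \emph{braided Lie bialgebra} is a graded object $L$ with a pair $\mu=(b,\delta)\in T$ which is the first order term of a deformation of $\mB(L)$ over $\C[t]/t^3$. An isomorphism is an isomorphism of graded objects that preserves $b$ and $\delta$.
\end{defn}

\begin{prop}\label{identities}
Let $\mu\in T$.
\begin{enumerate}
\item It is the first order term of a deformation over $\C[t]/t^2$, unique up to isomorphism. All the Bockstein maps $\partial$ of this deformation are linear in $\mu$.
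\item Suppose that the $(n-1)$-truncation of this deformation extends to $\C[t]/t^3$. For any such extension, the minimal model of $\Kt_n$ has $d^{-1}=t^2\pi$, where $\pi$ is a quadratic function of $\mu_{<n}$ alone.
\item The pair $\mu$ is a braided Lie bialgebra if and only if the identities (\ref{axioms}) hold in each successive degree. In the coordinates of Theorem \ref{homog}, this means that $\mu\in S(\C)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{moduli}, a deformation over $\C[t]/t^r$ is pulled back from a point $t\mu+t^2\nu+\cdots$ of $S$. The quadrics impose no condition modulo $t^2$. Modulo $t^3$ they say exactly that $\mu\in S(\C)$.

The complexes $K^\mp$ are minimal models of the bar and cobar complexes, and their differentials are linear in the coordinates. So the first order term is $\mu$, and the remaining Bockstein maps are the $d^a(\mu)$ with $a\neq-1$. Modulo $t^3$, the middle differential is $t^2d^{-1}(\mu)$. Minimal models are unique up to an isomorphism which is the identity modulo $t$, so $\pi=d^{-1}(\mu)$ is well defined. The equations (\ref{On}) now read as (\ref{axioms}).
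\end{proof}

\begin{rem}
The maps $\partial$ and $\pi$ can be computed by linear algebra. Choose a contraction $h$ of $\Kt_n(\mB(L))$ onto its cohomology, and write the deformed differential as $d+td_1+t^2d_2$. By the homological perturbation lemma, $\partial$ is induced by $d_1$, and $\pi$ by $d_2-d_1hd_1$.
\end{rem}

\begin{exmp}
For vector spaces, $\mB(L)=\Sym(L)$ and $\Lambda_pL=\Lambda^pL=\wedge^pL$. The first order terms of second order deformations of $\Sym(L)$ are the usual Lie bialgebra structures \cite{Dr,GS}. So Theorem \ref{main} becomes the Etingof--Kazhdan correspondence for positively graded objects.
\end{exmp}

\begin{exmp}
Let $\zeta$ have order $N>1$, and braid $\Z/N$-graded spaces by $\zeta^{ij}$. Take $L=\C x\oplus W$, where $x$ has degree $1$ and class $1\in\Z/N$, and $W$ has degree $N$ and class $0$. Then $\mB(L)=\C[x]/x^N\otimes\Sym(W)$. A bracket is a vector $e\in W$, its value on the relation $x^N$. A cobracket is a covector $f\in W^*$.

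Suppose that $y$ has reduced coproduct $\sum_{0<a<N}x^a\otimes x^{N-a}/[a]![N-a]!$. A direct calculation shows that the reduced coproduct of $xy-yx$ is
$$\frac{1-\zeta}{[N-1]!}\,(x^N\otimes x-x\otimes x^N).$$
So in degree $N+1$ the map $\pi$ is a nonzero multiple of $e\otimes f$, and the third identity forces $e=0$ or $f=0$. When $\dim W=1$ there are three solutions up to isomorphism. They give $\mB(L)$, the polynomial algebra $\C[x]$, and Lusztig's divided power algebra.
\end{exmp}

\begin{exmp}
Let $A$ be the positive part of the De Concini--Kac quantum group of type $A_2$, at a root of unity of odd order $N>3$. Here $L$ is spanned by the generators $E_1,E_2$ and by classes corresponding to $E_1^N$, $E_2^N$ and $E_{12}^N$. These three powers generate the coordinate ring of a Heisenberg group, whose only primitives are the combinations of $E_1^N$ and $E_2^N$. By Theorem \ref{ce}, $\delta$ vanishes below degree $2N$, while $\delta b\neq0$ in degree $2N$.

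Thus $\pi$ has terms which are quadratic in $b$ alone. Unlike in the symmetric case, a bracket can force a cobracket. This is why Lie algebras do not suffice even for primitively generated Hopf algebras.
\end{exmp}

\section{Perverse sheaves and weights}\label{weights}

\subsection{The sheaves of a Hopf algebra}

Let $\Sym^n$ be the variety of effective divisors of degree $n$ on the affine line, stratified by multiplicities. Let $i:Z_n\to\Sym^n$ be the small diagonal, and $j:U_n\to\Sym^n$ its complement. Functors on sheaves are derived. Since $Z_n$ is an affine line, a complex on it with locally constant cohomology is determined by its global sections. We write
$$\iota^*F=R\Gamma(Z_n,i^*F)[-1],\qquad\iota^!F=R\Gamma(Z_n,i^!F)[-1].$$

For a composition $\bm=(m_1,\dots,m_k)$ of $m$, let $Y_\bm\subseteq\prod\Sym^{m_s}$ be the open set of tuples of divisors with disjoint supports and distinct centres of mass. Addition of divisors is an \'etale map $a:Y_\bm\to\Sym^m$. The centres of mass give a map $c:Y_\bm\to\PConf_k$ to the ordered configuration space. Let $Z_\bm\cong\PConf_k$ be the closed subset of $Y_\bm$ on which each divisor is supported at one point.

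For simple objects $X,X_1,\dots,X_k$, the braiding defines a local system $\LL^X_{X_1\dots X_k}$ on $\PConf_k$ with fibre $\Hom(X,X_1\otimes\dots\otimes X_k)$. By property {\bf F}, it has finite monodromy. The braided external product of $\bC_R$-valued sheaves is the sheaf on $Y_\bm$ with components
$$(F_1\circledast\dots\circledast F_k)_X=\bigoplus_{X_1,\dots,X_k}c^*\LL^X_{X_1\dots X_k}\otimes\big((F_1)_{X_1}\boxtimes_R\dots\boxtimes_R(F_k)_{X_k}\big).$$
The local systems $\LL$ come with isomorphisms for permuting the points. They also come with cabling isomorphisms, defined where the points gather into small clusters.

\begin{thm}[Kapranov--Schechtman]\label{ks}
Let $R$ be a finite dimensional local $\C$-algebra. Let $A$ be an $n$-truncated Hopf algebra over $R$, where we allow $A_n$ not to be projective. There are $\bC_R$-valued perverse sheaves $F_m$ on $\Sym^m$, for $m\le n$, constructible for the stratification and natural in $(R,A)$, with the following properties.
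\begin{enumerate}
\item For each $\bm$ there is a germ along $Z_\bm$ of an isomorphism
\begin{equation}\label{germ}
a^*F_m\cong F_{m_1}\circledast\dots\circledast F_{m_k}.
\end{equation}
These germs are compatible with permuting the parts of $\bm$. They are also compatible with subdivision: if $\bm'$ subdivides $\bm$, then at points of $Z_{\bm'}$ near $Z_\bm$, the germ for $\bm'$ is the composite of that for $\bm$, those for the subdivided parts, and cabling.
\item The sheaf $G=j^*F_n$ depends only on $A_{<n}$, and its formation commutes with change of rings.
\item The triangle $\iota^!F_n\to\iota^*F_n\to\iota^*j_*G$ is naturally isomorphic to the triangle
$$\Cob_n(A)\to\Barc_n(A)\to\Kt_n(A)$$
of (\ref{tri}).
\end{enumerate}
\end{thm}

This is the construction underlying the main theorem of \cite{KS1}; we do not need the fact that it is an equivalence. We add two comments on how the statement is read off.

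First, \cite{KS1} works over a field. But $F_n$ is an explicit complex of cellular sheaves. Its stalks are sums of tensor products of the $A_m$, and its maps are composites of products, coproducts and braidings. So it is defined over $R$, is exact in these tensor products, and commutes with change of rings. In \cite{KS2} the construction is given with values in an arbitrary abelian category.

Second, the complex $F_n$ is the Cousin complex for the pattern of coincidences among the imaginary parts of a divisor. On the diagonal it is $\Barc_n(A)$. Its last term is supported where all imaginary parts agree. There it is constant on the cells given by the real parts, with the coproducts as generization maps. This term has stalk $A_n$ on the diagonal, and its cochains with support in the diagonal form $\Cob_n(A)$. Hence $\iota^!F_n\to\iota^*F_n$ is induced by the identity of $A_n$, which gives part 3.

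Every $(n-1)$-truncated Hopf algebra has an initial extension to degree $n$, possibly not projective, namely $A_n=\cok d^{-2}$. Applying the theorem to it defines $G$ and an isomorphism
\begin{equation}\label{link}
\iota^*j_*G\simeq\Kt_n(A),
\end{equation}
compatible with part 3 for every other extension.

A bar over a sheaf will denote the case $A=\mB(L)$, $R=\C$.

\begin{lem}\label{ic}
We have $\overline F_n=j_{!*}\overline G\oplus i_*L_n[1]$. This sheaf is a sum of intersection complexes of local systems on strata. On the stratum of type $\bm$, the local system pulls back to a sum of the $\LL$'s on $Z_\bm$.
\end{lem}

\begin{proof}
By part 3, the largest subobject and the largest quotient of $\overline F_n$ supported on $Z_n$ correspond to $P(\mB(L))_n$ and $Q(\mB(L))_n$. The map between them is an isomorphism, which gives the splitting. By (\ref{germ}) and induction, $\overline G$ is locally a sum of intersection complexes. Decompositions by support are unique, so the local ones glue. The summand whose support is the closure of the stratum $\bm$ comes from $\circledast_s\, i_*L_{m_s}[1]$.
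\end{proof}

\subsection{The action of Frobenius}

Fix $N$, and consider only degrees $n\le N$ and deformations of $\mB(L)$. Then only finitely many local systems $\LL$ occur.

Choose a prime $\ell$ and an isomorphism $\C\cong\overline\Q_\ell$. The sheaves $F_n$ and $G$ of a deformation are iterated extensions of $\overline F_n$ and $\overline G$. By Lemma \ref{ic} and the comparison theorem \cite[\S6.1]{BBD}, we may therefore regard them, and all morphisms between them, as \'etale objects on varieties over $\overline\Q$.

Each $\LL$ is trivialized by a finite cover, so it descends to a number field $k$ with finite arithmetic monodromy. The Galois group of $k$ acts through a finite quotient on the spaces containing the permutation and cabling isomorphisms. Indeed, on trivializing covers it only permutes the finitely many connected components of the relevant spaces and punctured neighbourhoods. After enlarging $k$, we may assume that all these isomorphisms are Galois invariant.

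Let $\phi$ be a geometric Frobenius element at a prime of $k$ of norm $q$. We choose the prime outside a finite set, so that the strata, the intersection complexes of the $a_*\LL$, and their stalks and cohomology all have good reduction. An eigenvalue of absolute value $q^{w/2}$ is said to have \emph{weight} $w$.

\begin{defn}
Let $\phi_R$ be an automorphism of $R$. A \emph{Weil structure} on an $R$-linear sheaf $F$ is a $\phi_R$-semilinear isomorphism $\phi^*F\to F$. Weil structures on $F_1,\dots,F_{n}$ are \emph{admissible} if they preserve the germs (\ref{germ}), and their reductions act by $q^{-1/2}$ on the summands $i_*L_m[1]$ of Lemma \ref{ic}.
\end{defn}

We let $\phi$ act on $\iota^*$ and $\iota^!$ by $q^{1/2}$ times the natural action. With this convention it acts trivially on $L_m$.

\begin{lem}\label{glue}
Admissible Weil structures on $F_1,\dots,F_{n-1}$ induce a unique Weil structure on $G$ which preserves the germs (\ref{germ}).
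\end{lem}

\begin{proof}
Call a perverse sheaf on $U_n$ a \emph{gluing} of $F_1,\dots,F_{n-1}$ if it is equipped with germs (\ref{germ}), for all compositions of $n$ with at least two parts, satisfying the compatibilities of Theorem \ref{ks}.

Any two gluings are uniquely isomorphic. Indeed, every point of $U_n$ is in the image of some $Z_\bm$, so the germs give an isomorphism near each point. The compatibilities say that these local isomorphisms agree, and morphisms of perverse sheaves form a sheaf.

The notion of a gluing is algebraic. A germ is a section of the restriction to $Z_\bm$ of a constructible sheaf of homomorphisms. Compatibility with a subdivision $\bm'$ is an equality of two sections of the sheaf obtained by pushing forward from $Z_{\bm'}$ and restricting to $Z_\bm$. The remaining ingredients are the maps $a$ and $c$, the local systems $\LL$, and their permutation and cabling isomorphisms. All of these are invariant under $\phi$.

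Therefore $\phi^*G$ is a gluing of the $\phi^*F_m$. The given Weil structures identify these sheaves and their germs with the $F_m$, semilinearly. Uniqueness of gluings now gives the Weil structure on $G$.
\end{proof}

Define
$$w(a)=a\quad(a<0),\qquad w(a)=a+1\quad(a\ge0).$$

\begin{lem}\label{pure}
In the setting of Lemma \ref{glue}, the eigenvalues of $\phi$ on $\Kb_n^a=H^a(\iota^*j_*\overline G)$ have weight $w(a)$.
\end{lem}

\begin{proof}
Put $I=j_{!*}\overline G$. Its Weil structure preserves the decomposition by supports. On each summand, it is determined by its restriction to the stratum. On a stratum of dimension $s$, admissibility shows that it pulls back to $q^{-s/2}$ times the descent datum on a sum of the $\LL[s]$. So $I$ is a summand of a sum of intersection complexes of the $a_*\LL$, each scaled to have weight $0$. By Gabber's theorem \cite[\S5.3]{BBD}, $I$ is pure of weight $0$.

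Dilation contracts $\Sym^n$ to the divisor $n\cdot0$ and preserves the strata. Hence $H^b(\Sym^n,I)$ is isomorphic to the $b$th stalk cohomology of $I$ at that point. The former has weights at least $b$, and the latter has weights at most $b$ \cite[\S5.1]{BBD}. It follows that $H^a(\iota^*I)$ has weight $a$. The same argument applied to the Verdier dual of $I$ shows that $H^a(\iota^!I)$ has weight $a$.

Finally, $\iota^*I$ lies in negative degrees and $\iota^!I$ in positive degrees. So the triangle $\iota^!I\to\iota^*I\to\iota^*j_*\overline G$ identifies $\Kb_n^a$ with $H^a(\iota^*I)$ for $a<0$, and with $H^{a+1}(\iota^!I)$ for $a\ge0$.
\end{proof}

We apply this to the universal family. Fix $r\geq 1$ and put $R_n=\OO_n/\mm^r$. In the next statement $K_n$ denotes its reduction to $R_{n-1}$.

\begin{prop}\label{frob}
For $n\le N$ there are compatible automorphisms $\phi_n$ of $R_n$, and $\phi_{n-1}$-semilinear automorphisms $\psi_n$ of the complexes $K_n$, such that:
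\begin{enumerate}
\item the eigenvalues of $\psi_n$ on $\Kb_n^a$ have weight $w(a)$;
\item over $R_n$, the maps $b_n$ and $\delta_n$ intertwine $\psi_n$ with $\phi_n\otimes1$ on $R_n\otimes L_n$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct these by induction, together with admissible Weil structures on the sheaves $F_1,\dots,F_n$ of $\cA$ over $R_n$.

Suppose that this has been done for $n-1$. Lemma \ref{glue} gives a Weil structure on $G$ over $R_{n-1}$. By (\ref{link}), it induces a semilinear automorphism of $K_n$ in the derived category. Since $K_n$ is a bounded minimal complex of free modules, this is represented by an automorphism $\psi_n$ of the complex. Naturality for the reduction $G\to\overline G$ shows that $\psi_n$ induces the action of $\phi$ on $\Kb_n$. So part 1 follows from Lemma \ref{pure}.

There is a unique extension of $\phi_{n-1}$ to the polynomial ring $R_{n-1}[b_n,\delta_n]$ for which part 2 holds. It preserves the ideal in (\ref{On}), because $\psi_n$ commutes with $d$. It also preserves $\mm$, so it descends to an automorphism $\phi_n$ of $R_n$.

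Now extend scalars to $R_n$. By Theorem \ref{ks} and Lemma \ref{reduce}, the second map of the triangle
$$F_n\to j_*G\to i_*i^!F_n[1]$$
is adjoint to the map $K_n\to K_n^+[1]$ of (\ref{tri}). By part 2, $\psi_n$ and $\phi_n\otimes1$ define an automorphism of $K_n^+$ compatible with this map. So the last two terms of the triangle have compatible Weil structures. Completing them to a morphism of triangles gives a Weil structure on $F_n$.

This structure restricts to the given one on $G$, so it preserves the germs (\ref{germ}). Its reduction acts trivially on $H^0(\iota^!\overline F_n)=L_n$, that is, by $q^{-1/2}$ on $i_*L_n[1]$. Hence it is admissible.
\end{proof}

\section{The proof of Theorems \ref{main}, \ref{pbw} and \ref{ce}}\label{proof}

The automorphisms of Proposition \ref{frob} depend on $N$ and $r$, and they need not commute with $H$. We remove both defects by passing to derivations, which can be averaged.

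\begin{defn}
An \emph{Euler structure of level $(N,r)$} consists of the following data for $n\le N$:
\begin{itemize}
\item compatible derivations $D_n$ of $R_n=\OO_n/\mm^r$ which preserve $\mm$;
\item $\C$-linear endomorphisms $\nabla_n$ of $K_n/\mm^rK_n$ which commute with $d$, satisfy the Leibniz rule for $D_{n-1}$, and act on $\Kb_n^a$ by the scalar $-w(a)$.
\end{itemize}
We require that, over $R_n$, the maps $b_n$ and $\delta_n$ intertwine $\nabla_n$ with $D_n\otimes1$.
\end{defn}

Since $w(-1)=-1$ and $w(0)=1$, the last condition implies that $D_n$ acts as the identity on $\mm/\mm^2$.

\begin{proof}[Proof of Theorem \ref{homog}]
Decompose $R_n$ and $K_n/\mm^rK_n$ into generalized eigenspaces of $\phi_n$ and $\psi_n$. Let $D_n$ and $\nabla_n$ act on each of these by minus the weight of the eigenvalue. Generalized eigenvalues multiply under products and are preserved by intertwining maps. So Proposition \ref{frob} shows that this is an Euler structure of level $(N,r)$.

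The conditions defining an Euler structure are affine linear. Hence those of level $(N,r)$ form a nonempty finite dimensional affine space, on which the reductive group $H_N$ acts algebraically. Its fixed points again form a nonempty affine space. As $N$ and $r$ vary, these form an inverse system with affine transition maps. Images stabilize by finite dimensionality, so the limit is nonempty. Choose an element of it.

By part 3 of Lemma \ref{nak}, the resulting invariant operators act on each isotypic component of $\OO_n$ and of $K_n^a$. They therefore act on $\OO_n$ and $K^a_n$ themselves. The derivation $D_n$ acts on $\mm^s/\mm^{s+1}$ by $s$, and $\nabla_n$ acts on $\mm^sK_n^a/\mm^{s+1}K_n^a$ by $s-w(a)$. These scalars are distinct for distinct $s$, so both operators are diagonalizable.

The eigenspaces of $D_n$ give the grading of $\OO_n$. The eigenspace of $\nabla_n$ on $K_n^a$ with eigenvalue $-w(a)$ maps isomorphically to $\Kb_n^a$. By Lemma \ref{nak}, it gives an equivariant identification $K_n^a\cong\OO_{n-1}\otimes\Kb_n^a$.

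In these bases, the entries of $d^a$ have degree $w(a+1)-w(a)$. This is $2$ for $a=-1$, and $1$ otherwise. The entries of $b_n$ have degree $-w(-1)=1$, and those of $\delta_n$ have degree $w(0)=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{ce}]
By Proposition \ref{identities}, the coordinates of Theorem \ref{homog} identify $S(\C)$, equivariantly for $H$, with the set of Lie bialgebra structures $\mu$ on $L$. Define $U(L)$ to be the fibre of $\cA$ at $\mu$. Theorem \ref{main} is then Proposition \ref{moduli}.

By Lemmas \ref{extend} and \ref{reduce}, the bar and cobar complexes of $U(L)$ are homotopy equivalent to the fibres of $K_n^-$ and $K_n^+$ at $\mu$. Their differentials are linear in $\mu$, and so are equal to $\partial$. This proves Theorem \ref{ce}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pbw}]
By Lemma \ref{nak}, we have $\cA_n\cong\OO_n\otimes\mB(L)_n$ equivariantly. So the structure maps of $U(L)$ are equivariant polynomial functions of $\mu$, equal at the origin to those of $\mB(L)$.

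We claim that there is a cocharacter $\lambda$ of $H$ with $\lim_{t\to0}\lambda(t)\mu=0$. Equivalently, there is a finite decreasing filtration $W$ on each $L_n$ which $b$ and $\delta$ raise by at least one. Suppose that it has been defined and split on $L_{<n}$. Then $(\Lambda_2L)_n$ and $(\Lambda^2L)_n$ inherit filtrations. The map $\pi$ is equivariant and quadratic in $\mu_{<n}$, so it raises filtration by at least two.

Choose $s_0$ with $W^{s_0}(\Lambda_2L)_n=0$, and set
$$W^sL_n=\delta^{-1}\big(W^{s+1}(\Lambda^2L)_n\big)\quad(s\le s_0),\qquad W^sL_n=0\quad(s>s_0).$$
Then $\delta$ raises filtration by construction, and $b$ does because $\delta b=\pi$. This proves the claim.

The cocharacter $\lambda$ gives a second grading of the Hopf algebra $\mB(L)$. By equivariance, the structure maps of $U(L)$ are those of $\mB(L)$ plus terms which strictly raise this grading. The corresponding decreasing filtration is the one required.
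\end{proof}

\section{Primitives and the tensor algebra}

Recall that a \emph{pre-Nichols algebra} of $V$ is a Hopf algebra generated by its degree one part $V$. Dually, a \emph{post-Nichols algebra} of $V$ is one whose primitives are exactly its degree one part $V$. The diagram of a pointed Hopf algebra is of the second kind \cite{AS}. Theorems \ref{main} and \ref{ce} give at once:

\begin{cor}
Up to isomorphism, the pre-Nichols algebras of $V$ correspond to the braided Lie bialgebras with $L_1\cong V$ and $b$ surjective in degrees greater than one. The post-Nichols algebras correspond to those with $L_1\cong V$ and $\delta$ injective in degrees greater than one.
\end{cor}

The largest pre-Nichols algebra is the tensor algebra $T(V)$. Its primitives are the free algebra on $V$ over the unital braided primitive operad of \cite[\S5.2]{W}.

\begin{cor}\label{free}
Let $\mL$ be the braided Lie bialgebra with $U(\mL)\cong T(V)$. Then $\mL_1=V$, and for $n\ge2$ the complex
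$$\cdots\xrightarrow{\partial}(\Lambda_3\mL)_n\xrightarrow{\partial}(\Lambda_2\mL)_n\xrightarrow{b}\mL_n\to0$$
is exact. The cobracket on $\mL_n$ is induced by $\pi$, and $P(T(V))\cong\ker(\delta:\mL\to\Lambda^2\mL)$.
\end{cor}

\begin{proof}
For a tensor algebra, $\Tor_1=V$ and the higher $\Tor$ groups vanish. Apply Theorem \ref{ce} and the identity $\delta b=\pi$.
\end{proof}

The terms to the left of $\mL_n$, their differentials, and $\pi$ all depend only on $\mL_{<n}$. So this is a recursive presentation of $\mL$: it is generated from $V$ by brackets, and the Jacobi identity gives all the relations. We do not obtain a presentation of the operad of primitives itself, as sought in \cite[\S5.3]{W}. Instead, the primitives appear as the kernel of one map on an object which does have a presentation.

By \cite{ETW}, the homology of the braid groups with coefficients in $V^{\otimes n}$, twisted by the sign, is the $\Cotor$ of $T(V)$. Theorem \ref{ce} therefore computes it as the cohomology of $(\Lambda^\bullet\mL,\partial)$. This includes the complex homology of Hurwitz spaces.

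\section{A comparison with existing constructions}\label{compare}

The theorems of Kharchenko \cite{Kh}, Ardizzoni \cite{Ar} and Westerland \cite{W} concern primitively generated Hopf algebras, and do not require a grading. They recover a Hopf algebra from operations induced by its own product. In the graded case, Theorem \ref{pbw} replaces the infinite sequence of filtrations in \cite[Theorem 2]{W} by a single one. Our $L$ is isomorphic, as a graded object, to the space $P(A^{(\infty)})$ defined there. What is new here is the existence statement: every solution of the quadratic identities (\ref{axioms}) comes from a Hopf algebra of the same size as $\mB(L)$.

Meir \cite{Me} studied varieties of Hopf algebra structures, and related their closed orbits to Nichols algebras. Section \ref{build} is an explicit form of this picture. Its factorizations are modelled on the gluing of perverse sheaves by MacPherson and Vilonen \cite{MV}. Deformations of bialgebras are governed by the cohomology of Gerstenhaber and Schack \cite{GS}, and Angiono, Kochetov and Mastnak \cite{AKM} used its braided version to prove rigidity results for Nichols algebras. In that language, Theorem \ref{homog} says that a graded deformation of a Nichols algebra has no obstructions beyond the first one.

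For vector spaces, Theorem \ref{main} is due to Etingof and Kazhdan \cite{EK}; see also \cite{EE}. Tamarkin \cite{Ta} derived it from the formality of the little disks operad, and Ginot and Yalin \cite{GY} proved formality of the deformation complex of a symmetric bialgebra. These results deform a symmetric algebra. In Theorem \ref{main} the starting point is an arbitrary Nichols algebra, whose relations may have any arity.

The description of Nichols algebras by intersection complexes goes back to Bezrukavnikov, Finkelberg and Schechtman \cite{BFS} for small quantum groups, and is due to Kapranov and Schechtman \cite{KS1} in general. Ma \cite{Ma} has studied weight filtrations on Hurwitz spaces through quantum shuffle algebras, which is closely related to the case of Theorem \ref{ce} discussed in the last section. The principle that purity makes a deformation space quadratic is familiar from Goldman and Millson \cite{GM}, and in its Frobenius form from Pridham \cite{Pr}. Petersen \cite{Pe} used a similar grading argument for the little disks operad.

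\begin{ques}
Can $U$ be chosen to be an equivalence for all morphisms, and not only for isomorphisms? Does Theorem \ref{homog} hold in semisimple braided categories without property {\bf F}?
\end{ques}

\end{document}
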